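\documentclass[11pt,letterpaper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage[left=3cm,right=3cm,top=3cm,bottom=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{question}[subsection]{Question}
\newtheorem{remark}[subsection]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Tc}{\mathcal{T}}
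\newcommand{\Yc}{\mathcal{Y}}
\newcommand{\Wp}{\mathcal{W}(p)}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\cG}{{\check G}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ux}{{\underline{x}}}
\newcommand{\uy}{{\underline{y}}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\FT}{\mathrm{FT}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\LS}{\mathrm{LS}}
\newcommand{\Ran}{\mathrm{Ran}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Vac}{\mathrm{Vac}}
\newcommand{\Fus}{\mathrm{Fus}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\Sat}{Sat}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\DS}{DS}
\DeclareMathOperator{\coeff}{coeff}
\DeclareMathOperator{\ev}{ev}

\begin{document}
\title[Logarithmic conformal blocks]{Generalized theta functions and a Verlinde formula for logarithmic conformal blocks}
\author{Claude}
\date{Autonomous unpublished manuscript}

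\begin{abstract}
Conformal blocks of integrable affine vertex algebras are generalized theta functions, and the Verlinde formula gives their dimensions. We prove logarithmic analogues of both statements. For a simply laced group $G$ with Coxeter number $h$ and $p\ge\max(2,h-1)$, the conformal blocks of the Feigin--Tipunin algebra $\FT_p$, twisted by any local system $E$ for the dual group, are the sections on $\Bun_G$ of the $(p-h)$-th power of the determinant line bundle with coefficients in the Hecke eigensheaf of $E$. The isomorphism extends to chiral homology in every degree. For the triplet algebras $\Wp$ we give a closed formula for the ranks of the sheaves of coinvariants in every genus $g\ge2$. It shows that their Chern characters do not form a cohomological field theory.
\end{abstract}

\maketitle

Two theorems about the affine vertex operator algebras $L_k(\fg)$, for $k$ a positive integer, account for much of the role of conformal blocks in algebraic geometry. The first identifies the conformal blocks on a smooth projective curve $C$ with the space $H^0(\Bun_G,\Lc^k)$ of generalized theta functions \cite{BL,Fa,KNR}. Here $\Lc$ is the positive generator of the Picard group of the stack of $G$-bundles on $C$. The second is the Verlinde formula for the dimension of this space \cite{TUY,Fa}. For $G=\mathrm{SL}_2$ and genus $g$, the dimension is
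\[
v_g(k)=\Big(\frac{k+2}{2}\Big)^{g-1}\sum_{j=1}^{k+1}\Big(\sin\frac{\pi j}{k+2}\Big)^{2-2g}.
\]

Damiolini, Gibney and Krashen \cite{DGK} asked how much of this theory survives for vertex operator algebras (VOAs) which are strongly finite but not rational. These are called logarithmic, and the basic examples are the triplet algebras $\Wp$. They proved that the sheaves of coinvariants are coherent. Zhang then showed that these sheaves can fail to be locally free at nodal curves \cite{Zh}. Gui and Zhang proved a sewing theorem for smooth curves \cite{GZ3,GZ5}, and McRae proved that the module categories are modular \cite{Mc}. To our knowledge, neither of the two theorems above has had a logarithmic counterpart beyond free field examples. We supply both, in Theorems \ref{thm:theta} and \ref{thm:verlinde}.

\smallskip
We need some notation to state the first (see \S\ref{sec:prelim} for details). Let $G$ be simple, simply connected and simply laced, with Coxeter number $h$ and Langlands dual group $\cG$. Let $p\ge\max(2,h-1)$ be an integer. The Feigin--Tipunin algebra $\FT_p$ is a VOA with an action of $\cG$, and it equals $\Wp$ for $G=\mathrm{SL}_2$. A $\cG$-local system $E$ on $C$ determines a twist $\FT_{p,E}$ of this algebra. It also determines a complex of D-modules $\Aut_E$ on $\Bun_G$, the Hecke eigensheaf of the geometric Langlands correspondence. Theorem \ref{thm:theta} gives isomorphisms
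\begin{equation}\label{eq:intro1}
H_i^{\ch}(C,\FT_{p,E})^*\;\cong\;H^i\big(\Bun_G,\ \Aut_E\otimes\Lc^{\,p-h}\big)
\end{equation}
for all $C$, $E$ and $i$. On the left is chiral homology, and on the right is quasi-coherent cohomology. For $i=0$ and $E$ trivial, the left side is the usual space of conformal blocks. So one passes from the rational theory at level $p-h$ to the logarithmic theory by replacing the structure sheaf of $\Bun_G$ with an eigensheaf.

Theorem \ref{thm:verlinde} computes the dimensions for $\Wp$, with arbitrary simple modules at the marked points. For the vacuum module and $g\ge2$ it reads
\begin{equation}\label{eq:intro2}
\dim\,[\Wp]_C\;=\;2^g\,p^{\,3g-3}\;+\;3\cdot 2^{\,2g-3}\,v_g(p-2).
\end{equation}
In genus two this is $5p^3-p$. By \eqref{eq:intro1}, it is also a Verlinde formula for the eigensheaf of the trivial local system (Corollary \ref{cor:aut}). It is observed in \cite[\S6]{DGK} that no cohomological field theory is apparent in the logarithmic case. Corollary \ref{cor:cohft} shows that for $\Wp$ none exists.

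The main step towards \eqref{eq:intro1} is Proposition \ref{prop:main}. It identifies $\FT_p$ with the Drinfeld--Sokolov reduction of the chiral Hecke algebra of Beilinson and Drinfeld (see \cite[Ch.~20]{FBZ}), formed at level $p-h$. At this level the chiral Hecke algebra is a complex, and we do not compute its operator products. We use instead the fact that $\PP^1$ has only one local system. This forces certain genus zero $W$-algebra conformal blocks to be constant across all diagonals, and that determines the operator products. The rest of the proof follows the critical level argument of \cite{GLC2}, and rests on the computation of Whittaker coefficients in \cite{CF,GLC2}.

An identification like \eqref{eq:intro1} is suggested by the gauge theories of Creutzig, Dimofte, Garner and Geer \cite{CDGG}, whose state spaces are expected to be the derived conformal blocks of $\FT_p$; see also \cite{FGai}. The first term of \eqref{eq:intro2} is the dimension predicted in \cite{CDGG} for a generic twist. The Verlinde formula for the related quantum group theories in \cite{BCGP} requires a generic twist or a projective insertion, and the remaining case is left open there. The logarithmic Verlinde formulas of \cite{CG,GR} concern fusion rules. Our proof of \eqref{eq:intro2} uses an analogue of Ostrik's decomposition of the adjoint representation of the small quantum $\mathfrak{sl}_2$ at odd roots of unity \cite{Os}.

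\smallskip\noindent
\emph{Plan of paper:} The results we cite are collected in \S\ref{sec:prelim}. In \S\ref{sec:T} we define a functor from representations of $\cG$ to $W$-algebra modules and study it on $\PP^1$. We prove \eqref{eq:intro1} in \S\ref{sec:main}. The Verlinde formula is proved in \S\ref{sec:triplet}, which is independent of \S\S\ref{sec:T}--\ref{sec:main}. Consequences and open questions follow in \S\ref{sec:cons} and \S\ref{sec:questions}.

\section{Preliminaries}\label{sec:prelim}

We work over $\CC$, and $C$ is a smooth connected projective curve of genus $g$. Categories of sheaves, and functors between them, are derived. D-modules are left D-modules, and their fibers are derived $\Oo$-module fibers.

\subsection{Coinvariants and chiral homology}
Let $V$ be a VOA of CFT-type, and let $W^1,\dots,W^n$ be modules placed at distinct coordinatized points of $C$. As in \cite{DGK}, we write $[W^1\otimes\cdots\otimes W^n]_C$ for the space of coinvariants, leaving the points out of the notation. Its dual is the space of conformal blocks. The contragredient of a module $W$ is $W'$.

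Let $\Ran$ be the space of nonempty finite subsets $\ux\subset C$. A D-module $F$ on $\Ran$ is a compatible system of D-modules on the powers of $C$, and $\int_\ux F_\ux$ denotes its de Rham homology. It is \emph{unital} if it comes with coherent transition maps $F_\ux\to F_\uy$ for $\ux\subset\uy$. We use the formalism of \cite{BD} and of the appendices to \cite{GLC2}.

The VOA $V$ defines a unital factorization algebra on $C$, with changes of coordinates acting through the operators $L_m$, $m\ge-1$. Its chiral homology is $C^{\ch}(C,V)=\int_\ux V_\ux$, and $H_i^{\ch}$ is the cohomology of this complex in degree $-i$. For a factorization module $N$ at $\ux$, the complex $C^{\ch}(C,V;N)$ is the integral over $\uy\supset\ux$ of $N$ with $V$ inserted at $\uy\smallsetminus\ux$. This makes sense in families over $\ux$. For ordinary modules at distinct points the complex lies in degrees $\le0$, and the natural map $N\to H^{\ch}_0(C,V;N)$ is the projection onto the coinvariants \cite[\S\S4.2, 4.4]{BD}. If an algebraic group acts on $V$ and $E$ is a local system for that group, then $V_E$ is the factorization algebra obtained by twisting.

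\begin{lem}\label{lem:ran}
Let $\Bc$ be a D-module on $\Ran\times\Ran$ which is unital in both variables. Then
\[
\int_\ux\int_{\uy\supset\ux}\Bc_{\ux,\uy}\;\cong\;\int_\ux\int_\uy\Bc_{\ux,\uy}\;\cong\;\int_\ux\Bc_{\ux,\ux}.
\]
\end{lem}
\begin{proof}
This is a standard cofinality argument. The integral of a unital object can be computed on the version of the Ran space in which inclusions are morphisms. The same holds with marked points and in families (\cite[Theorem 4.6.2]{Ga}, \cite[Appendix C]{GLC2}). On such spaces, restriction along a map $r$ with a left adjoint $l$ preserves integrals. Indeed, pullback along $r$ is left adjoint to pullback along $l$, the latter preserves constant objects, and integration is left adjoint to the formation of constant objects. The inclusion $\{\uy\supset\ux\}\to\Ran$ has the left adjoint $\uy\mapsto\ux\cup\uy$. The diagonal $\Ran\to\Ran\times\Ran$ has the left adjoint $(\ux,\uy)\mapsto\ux\cup\uy$.
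\end{proof}

\subsection{Feigin--Tipunin algebras}
Fix $G$, $\cG$, $h$ and $p$ as in the introduction, and put $k=p-h$. Let $V^k$ be the universal affine VOA of $\fg$ at level $k$. Let $\DS$ be the Drinfeld--Sokolov reduction, and let $\sW=\DS(V^k)$ be the principal $W$-algebra. For a dominant coweight $\mu$ of $G$, let $U_\mu$ be the corresponding irreducible representation of $\cG$. Arakawa and Frenkel twist the reduction by the spectral flow $\mu$. They show that the twisted reduction of $V^k$ has cohomology only in degree zero, at every level \cite[\S2]{AF}. We call the resulting $\sW$-module $T_\mu$, so that $T_0=\sW$.

The algebra $\FT_p$ of \cite{FT} is the intersection of the kernels of the short screening operators on the lattice VOA of $\sqrt p$ times the root lattice. We need only the following result.

\begin{thm}[Sugimoto {\cite[Theorems 1.1, 1.2]{Su}}]\label{thm:sug}
The algebra $\FT_p$ is a simple VOA. It contains $\sW$, with the same conformal vector, as the invariants of an action of $\cG$, and
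\[
\FT_p\cong\bigoplus_\mu T_\mu^{\oplus\dim U_\mu}
\]
as a $\sW$-module. The modules $T_\mu$ are simple.
\end{thm}

The $T_\mu$ are the multiplicity spaces of the action, so they are pairwise non-isomorphic by \cite{DLM}. Since $\sW$ is simple, of CFT-type, and zero in weight one, we have $\sW'\cong\sW$.

\subsection{Hecke eigensheaves}
Let $D(\Bun_G)$ be the category of D-modules on $\Bun_G$. For an integer $m$, tensoring with $\Lc^m$ identifies it with the category of D-modules of level $m$. The critical level is $m=-h$. These identifications respect Hecke functors, because $\Lc$ comes from a factorizable central extension of the loop group. We write $\Sat$ for the geometric Satake functor and $\star$ for convolution. Let $\coeff$ be the vacuum Whittaker coefficient, a continuous functor from $D(\Bun_G)$ to complexes of vector spaces. We normalize it by the cohomological shift that makes (L3) below hold as written. This shift does not depend on $k$. Constant one-dimensional factors are trivialized throughout.

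Let $\LS$ be the derived stack of de Rham $\cG$-local systems on $C$, with universal local system $\Ec$. The functor $\Loc^{\rm spec}\colon\Rep(\cG)_\Ran\to\QCoh(\LS)$ twists by $\Ec$ and integrates over $\Ran$. We use the following from \cite[\S1]{GLC1}.

\begin{itemize}
\item[(L1)] The Hecke action of $\Rep(\cG)_\Ran$ on $D(\Bun_G)$ factors through $\Loc^{\rm spec}$. There is a continuous $\QCoh(\LS)$-linear functor $\LL\colon D(\Bun_G)\to\QCoh(\LS)$ with $\Gamma(\LS,\LL(-))\cong\coeff$.
\end{itemize}

\begin{defn}
For a local system $E$, let $i_E\colon\mathrm{pt}\to\LS$ be the corresponding point, and put $\delta_E=i_{E*}\CC$. The \emph{Hecke eigensheaf} $\Aut_E$ is the value at $\delta_E$ of the right adjoint of $\LL$.
\end{defn}

This is the object attached to $\delta_E$ by the geometric Langlands equivalence \cite{GLC5}, although we use only the adjunction. With the projection formula, the adjunction gives
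\begin{equation}\label{eq:adj}
\mathrm{RHom}(M,\Aut_E)\cong\big(i_E^*\LL(M)\big)^*\cong\Gamma\big(\LS,\delta_E\otimes\LL(M)\big)^*\cong\coeff(\delta_E\star M)^*
\end{equation}
for every $M\in D(\Bun_G)$.

\subsection{Localization}
Let $\mathrm{KL}_k$ be the factorization category of $G[[t]]$-integrable Kac--Moody modules of level $k$. Its unit $\Vac$ has fiber $V^k$ at a point. The reduction $\DS$ is a lax unital factorization functor, and it takes values in factorization $\sW$-modules. The following hold at every level, compatibly over $\Ran$. They are proved in \cite[Part II]{GLC2}, following \cite{CF}; the diagram for (L3) is also displayed in the introduction of \cite{GLC2}.

\begin{itemize}
\item[(L2)] The localization functor $\Loc\colon\mathrm{KL}_{k,\ux}\to D(\Bun_G)$ commutes with Hecke functors and is unchanged by insertion of the vacuum. The object $M_k=\Loc(\Vac)$ is the sheaf of differential operators of level $k$, that is,
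\[
\mathrm{RHom}(M_k,F)\cong\Gamma(\Bun_G,F\otimes\Lc^k)\qquad\text{for }F\in D(\Bun_G).
\]
\item[(L3)] For $N\in\mathrm{KL}_{k,\ux}$ there is a natural isomorphism $\coeff(\Loc N)\cong C^{\ch}(C,\sW;\DS(N))$.
\end{itemize}

\section{\texorpdfstring{$\sW$}{W}-modules from representations of the dual group}\label{sec:T}

In this section we construct a VOA $\Ac$ geometrically and prove that it is simple.

\subsection{The functor \texorpdfstring{$T$}{T}}
For representations $U_1,\dots,U_n$ of $\cG$, put
\[
\Tc(U_1,\dots,U_n)=\DS\big(\Sat(U_1,\dots,U_n)\star\Vac\big).
\]
This is a family of factorization $\sW$-modules over $C^n$. Write $T(U)$ for the fiber of $\Tc(U)$ at a coordinatized point. The fiber of $\Tc(U_1,\dots,U_n)$ is $\bigotimes_iT(U_i)$ at distinct points, and it is $T(\bigotimes_iU_i)$ on the main diagonal. The next lemma is known.

\begin{lem}\label{lem:CS}
$T(U_\mu)\cong T_\mu$. In particular, $T(U)$ is concentrated in degree zero.
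\end{lem}
\begin{proof}
The functor $\DS$, with its $\sW$-action, factors through the Whittaker coinvariants of the category of Kac--Moody modules \cite{Ra}. So $F\mapsto\DS(F\star V^k)$ factors through the Whittaker category of the affine Grassmannian. There $\Sat(U_\mu)$ has the same image as a shift of the delta function at $t^\mu$, by the geometric Casselman--Shalika formula \cite{FGV}. Convolution with this delta function is spectral flow, so we obtain the complex computing $T_\mu$. The shift cancels the one produced by the spectral flow of the ghosts. Neither shift depends on the level, and the cancellation is carried out at the critical level in \cite[\S18]{FG}.
\end{proof}

Some conventions replace $\mu$ by $-w_0\mu$ on one side of Lemma \ref{lem:CS}. This affects nothing below.

\subsection{The algebra \texorpdfstring{$\Ac$}{A}}
Let $R=\Oo(\cG)$. One of the two translation actions makes $R$ a commutative algebra in $\Rep(\cG)$, and the other acts on this algebra by automorphisms. Twisting by $E$ through the second action gives a commutative factorization algebra $R_E$ in $\Rep(\cG)$. The chiral Hecke algebra is $\Sat(R)\star\Vac$. We put
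\[
\Ac=T(R)=\bigoplus_\mu U_\mu^*\otimes T_\mu .
\]

\begin{lem}\label{lem:A}
The space $\Ac$ is a VOA with an action of $\cG$, and $\Ac^\cG=\sW$ has the same conformal vector. For every $C$ and $E$ we have $\DS(\Sat(R_E)\star\Vac)\cong\Ac_E$.
\end{lem}
\begin{proof}
The object $\DS(\Sat(R)\star\Vac)$ is a unital factorization algebra. Its construction is local on the curve and independent of coordinates, and it lies in degree zero by Lemma \ref{lem:CS}. It therefore comes from a quasi-conformal vertex algebra structure on $\Ac$ \cite[Chs.~19--20]{FBZ}. The construction is linear over D-modules on the powers of $C$, so it commutes with twisting by $E$.

Let $D_m$, for $m\ge-1$, be the operators by which infinitesimal changes of coordinates act on $\Ac$. It remains to show that $D_m=L_m$. This holds on $\sW$ \cite[Ch.~15]{FBZ}. Hence $D_m$ and $L_m$ have the same commutators with the fields of $\sW$, and $D_m-L_m$ acts on the simple module $T_\mu$ by a scalar $c_m$. Both families of operators satisfy the Witt relations, so $(m-n)c_{m+n}=0$ for all $m,n\ge-1$. Thus every $c_m$ vanishes. The weight spaces of $\Ac$ are finite dimensional by Theorem \ref{thm:sug}.
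\end{proof}

We have $T(U)=(U\otimes\Ac)^\cG$. The vertex operation $Y$ of $\Ac$ therefore gives intertwining operators of $\sW$-modules
\[
\Yc(-,z)\colon T(U_1)\otimes T(U_2)\to T(U_1\otimes U_2)((z)),
\]
natural in $U_1$ and $U_2$. Let $\Delta$ be the diagonal of $C^2$, and let $j$ be the inclusion of its complement. The vertex operation of a factorization algebra is the boundary map for $\Delta$ and $j$. By naturality, $\Yc$ is the expression in coordinates of the boundary map
\begin{equation}\label{eq:boundary}
j_*j^*\Tc(U_1,U_2)\longrightarrow\Delta_+\Tc(U_1\otimes U_2).
\end{equation}

\begin{prop}\label{prop:P1}
Let $U_1,\dots,U_n$ and $U$ be irreducible representations of $\cG$.
\begin{enumerate}
\item[(a)] At distinct points of $\PP^1$, the coinvariants for $\sW$ satisfy
\[
\dim\,[T(U_1)\otimes\cdots\otimes T(U_n)]_{\PP^1}=\dim\,(U_1\otimes\cdots\otimes U_n)^\cG.
\]
\item[(b)] The operator $T(\ev)\circ\Yc\colon T(U^*)\otimes T(U)\to\sW((z))$ is nonzero.
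\end{enumerate}
\end{prop}
\begin{proof}
Take $C=\PP^1$, and let $\Kc=C^{\ch}(\PP^1,\sW;\Tc(U_1,\dots,U_n))$. This is a complex of D-modules on $(\PP^1)^n$. We claim that its cohomology sheaves are direct sums of copies of $\Oo$.

By (L3), (L2) and (L1),
\[
\Kc\cong\Gamma\big(\LS,\ \LL(M_k)\otimes((U_1)_\Ec\boxtimes\cdots\boxtimes(U_n)_\Ec)\big).
\]
The classical stack underlying $\LS$ is $\iota\colon B\cG\to\LS$. Since $\LS$ is quasi-smooth, $\Oo_\LS$ has finitely many cohomology sheaves. Tensoring with its truncation filtration shows that $\LL(M_k)$ is a finite iterated extension of objects $\iota_*N$. Replacing $\LL(M_k)$ by $\iota_*N$ in the display gives the constant D-module $(N\otimes\bigotimes_iU_i)^\cG\otimes\Oo$. On $(\PP^1)^n$ the D-module $\Oo$ is simple and has no self-extensions, so its direct sums form a Serre subcategory. This proves the claim.

It follows that the dimension of $H^0$ of the fiber of $\Kc$ is the same at all points. At distinct points it is the left side of (a). On the main diagonal it is $\dim[T(\bigotimes_iU_i)]_{\PP^1}$. The dual of $[T_\mu]_{\PP^1}$ is $\Hom_\sW(T_\mu,\sW')$, which is $\CC$ for $\mu=0$ and zero otherwise. This proves (a).

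For (b), take $(U_1,U_2)=(U^*,U)$. The map from a module to its chiral homology gives a commutative square
\[
\begin{array}{ccc}
j_*j^*\Tc(U^*,U)&\longrightarrow&\Delta_+\Tc(U^*\otimes U)\\
\big\downarrow&&\big\downarrow\\
j_*j^*H^0(\Kc)&\longrightarrow&\Delta_+\Delta^*H^0(\Kc)
\end{array}
\]
whose top row is \eqref{eq:boundary}. By (a) we have $H^0(\Kc)\cong\Oo$, so the bottom row is the surjection $j_*\Oo\to j_*\Oo/\Oo$. The left arrow is surjective, since it is the projection to coinvariants and $j$ is affine. So the composite is nonzero. The right arrow kills the summands with $\mu\ne0$, so it factors through $T(\ev)$. This proves (b).
\end{proof}

\begin{lem}\label{lem:simple}
The VOA $\Ac$ is simple.
\end{lem}
\begin{proof}
A nonzero ideal $I$ is a submodule of the semisimple $\sW$-module $\Ac$. It is therefore the sum of its isotypic components, and it contains $\xi\otimes T(U)$ for some irreducible $U$ and some nonzero $\xi\in U^*$. Choose $u\in U$ with $\xi(u)\ne0$. For $t'\in T(U^*)$ and $t\in T(U)$, the component in $\sW$ of $Y(u\otimes t',z)(\xi\otimes t)$ is
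\[
\frac{\xi(u)}{\dim U}\,T(\ev)\,\Yc(t',z)t .
\]
By Proposition \ref{prop:P1}(b) we get $I\cap\sW\ne0$. Since $\sW$ is simple, $I$ contains the vacuum.
\end{proof}

\section{Logarithmic conformal blocks as theta functions}\label{sec:main}

\begin{thm}\label{thm:theta}
Let $G$ be simple, simply connected and simply laced, and let $p\ge\max(2,h-1)$. For every smooth connected projective curve $C$, every $\cG$-local system $E$ on $C$, and every integer $i$,
\[
H_i^{\ch}(C,\FT_{p,E})^*\;\cong\;H^i\big(\Bun_G,\ \Aut_E\otimes\Lc^{\,p-h}\big).
\]
In particular, the space of conformal blocks $[\FT_p]_C^*$ is isomorphic to $H^0(\Bun_G,\Aut_{\rm triv}\otimes\Lc^{p-h})$.
\end{thm}

The proof depends on the following proposition. The action of $\cG$ on $\FT_p$ in the theorem is the one it provides; see Remark \ref{rmk:action}.

\begin{prop}\label{prop:main}
There is an isomorphism of VOAs $\FT_p\cong\Ac$ which is the identity on $\sW$.
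\end{prop}

\begin{proof}
We show that every intertwining operator among the modules $T(U)$ comes from a map of representations. The vertex operation of $\FT_p$ then becomes a commutative multiplication.

\medskip\noindent
\textbf{Step (A)} Let $f\colon U_1\otimes\cdots\otimes U_n\to U$ be a map of representations, with $n=2$ or $3$. We claim that $f=0$ if
\begin{equation}\label{eq:vanish}
T(f)\,\Yc(t_1,z_1)\cdots\Yc(t_{n-1},z_{n-1})\,t_n=0\qquad\text{for all }t_i\in T(U_i).
\end{equation}
Since $\Ac$ is simple, the map $a\otimes b\mapsto Y(a,z)b$ is injective on $\Ac\otimes\Ac$ \cite[Lemma 3.1]{DM}. Applying this twice shows that $a\otimes b\otimes c\mapsto Y(a,z_1)Y(b,z_2)c$ is injective on $\Ac^{\otimes3}$. We may assume that the $U_i$ are irreducible. A nonzero $t_i\in(U_i\otimes\Ac)^\cG$ is then an injective map $U_i^*\to\Ac$. For $\eta\in U^*$, equation \eqref{eq:vanish} and the injectivity above give $(t_1\otimes\cdots\otimes t_n)(\eta\circ f)=0$ in $\Ac^{\otimes n}$. Hence $\eta\circ f=0$, which proves the claim.

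\medskip\noindent
\textbf{Step (B)} Let $U_1,U_2,U_3$ be irreducible. We claim that every intertwining operator
\[
T(U_1)\otimes T(U_2)\to T(U_3)((z))
\]
equals $T(f)\circ\Yc$ for a unique $f\in\Hom_\cG(U_1\otimes U_2,U_3)$. Proposition \ref{prop:P1}(a) with $n=2$ gives a nonzero map $T(U_3^*)\to T(U_3)'$. It is an isomorphism because both modules are simple. Intertwining operators therefore embed in the space of conformal blocks of $T(U_1)$, $T(U_2)$, $T(U_3^*)$ on $\PP^1$. By Proposition \ref{prop:P1}(a) with $n=3$, that space has the same dimension as $\Hom_\cG(U_1\otimes U_2,U_3)$. The map $f\mapsto T(f)\circ\Yc$ is injective by Step (A), so it is bijective.

\medskip\noindent
\textbf{Step (C)} By Theorem \ref{thm:sug} and Lemma \ref{lem:CS}, we can write $\FT_p=T(B)$ as a $\sW$-module. Here $B$ is a representation isomorphic to $R$, with $B^\cG=\CC\cdot1$, and $T(\CC\cdot1)$ is the subalgebra $\sW$. The components of the vertex operation of $\FT_p$ are intertwining operators. By Step (B), this operation equals $T(m)\circ\Yc$ for an equivariant map $m\colon B\otimes B\to B$. Write $ab=m(a\otimes b)$. The vacuum and creation axioms show that $1$ is a two-sided unit.

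Put $f(a\otimes b\otimes c)=a(bc)-b(ac)$. Locality in $\FT_p$ and locality in $\Ac$ together give
\[
(z_1-z_2)^N\,T(f)\,\Yc(t_1,z_1)\Yc(t_2,z_2)t_3=0
\]
for $t_1,t_2,t_3\in T(B)$ and $N$ large. The series lies in $T(B)((z_1))((z_2))$, on which $z_1-z_2$ is invertible. So $f=0$ by Step (A). Taking $c=1$ shows that $B$ is commutative, and then $f=0$ shows that it is associative.

A $\cG$-stable ideal $I$ of $B$ gives an ideal $T(I)$ of the simple algebra $\FT_p$, so $I$ is $0$ or $B$. Since $B$ has countable dimension, it admits a homomorphism to $\CC$. This induces an equivariant algebra homomorphism $\phi\colon B\to R$. Its kernel is a proper stable ideal, so $\phi$ is injective. The two sides have the same finite multiplicities, so $\phi$ is bijective. The required isomorphism is $T(\phi)$.
\end{proof}

\begin{remark}\label{rmk:action}
By Step (A), the automorphisms of $\Ac$ that fix $\sW$ pointwise are the equivariant automorphisms of the algebra $R$. These form the group $\cG$. So the action of $\cG$ on $\FT_p$ given by Proposition \ref{prop:main} is the action of Theorem \ref{thm:sug}, up to an automorphism of $\cG$.
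\end{remark}

We also need Beilinson's description of the skyscraper sheaf $\delta_E$; compare \cite{AGKRRV}.

\begin{lem}\label{lem:projector}
$\Loc^{\rm spec}(R_E)\cong\delta_E$.
\end{lem}
\begin{proof}
Let $S\to\LS$ be a map from a derived affine scheme, given by a family $\Ec_S$ of local systems. The twist of $R_E$ by $\Ec_S$ is the algebra of functions on $\mathrm{Isom}(E,\Ec_S)$, with its connection along $C$. The chiral homology of a commutative algebra is the algebra of functions on the derived scheme of horizontal sections of its spectrum \cite[\S4.6]{BD}. Here that scheme is $S\times_\LS\mathrm{pt}$. Its algebra of functions is the pullback of $\delta_E$ to $S$, naturally in $S$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:theta}}
By (L2) and \eqref{eq:adj},
\begin{equation}\label{eq:one}
\Gamma(\Bun_G,\Aut_E\otimes\Lc^k)\cong\mathrm{RHom}(M_k,\Aut_E)\cong\coeff(\delta_E\star M_k)^*.
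\end{equation}
By Lemma \ref{lem:projector}, (L1) and (L2),
\[
\delta_E\star M_k\cong\int_\ux\Sat(R_E)_\ux\star M_k\cong\int_\ux\Loc\big(\Sat(R_E)_\ux\star\Vac_\ux\big).
\]
Consider the D-module on $\Ran\times\Ran$ given by
\[
\Bc_{\ux,\uy}=\DS\big(\Sat(R_E)_\ux\star\Vac_{\ux\cup\uy}\big).
\]
By Lemma \ref{lem:A}, it has $\Ac_E$ at the points of $\ux$, and $\sW$ at the remaining points of $\uy$. It is unital in both variables, because $R_E$ is unital and $\DS$ is lax unital. The functor $\coeff$ commutes with integrals. So (L3) and Lemma \ref{lem:ran} give
\[
\coeff(\delta_E\star M_k)\cong\int_\ux\int_{\uy\supset\ux}\Bc_{\ux,\uy}\cong\int_\ux\Bc_{\ux,\ux}=C^{\ch}(C,\Ac_E).
\]
By Proposition \ref{prop:main}, the last term is $C^{\ch}(C,\FT_{p,E})$. Substituting in \eqref{eq:one} and taking cohomology proves the theorem. \qed

\section{A Verlinde formula for the triplet algebras}\label{sec:triplet}

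Let $V=\Wp$ with $p\ge2$. This VOA is strongly finite and not rational \cite{AM}. Its simple modules are $X_s^\pm$ for $1\le s\le p$, and $X_1^+=V$. Put $\theta_j=\pi j/p$.

\begin{thm}\label{thm:verlinde}
Let $C$ be smooth of genus $g\ge2$. Let $W^i=X_{s_i}^{\epsilon_i}$ for $1\le i\le n$, and let $m$ be the number of indices with $\epsilon_i=-$. Then
\begin{multline*}
\dim\,[W^1\otimes\cdots\otimes W^n]_C=\Big(1+(-1)^{pm+\sum_i(s_i-1)}\Big)(2p^3)^{g-1}\prod_{i=1}^ns_i\\
+\frac32\sum_{j=1}^{p-1}(-1)^{(j+1)m}\Big(\frac{2p}{\sin^2\theta_j}\Big)^{g-1}\prod_{i=1}^n\frac{\sin s_i\theta_j}{\sin\theta_j}.
\end{multline*}
\end{thm}

To prove this we determine the module that is inserted when a handle is removed.

\subsection{The module category}
Let $\Cc$ be the category of finite length $V$-modules. In this section $\boxtimes$ denotes the fusion product. We use the following facts from \cite{NT,TW}.

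The category $\Cc$ is rigid and braided, and its simple objects are self-dual. So $\boxtimes$ is exact, and projective objects are injective and form a tensor ideal. Let $P_s^\pm$ be the projective cover of $X_s^\pm$. It is also the injective hull, and $P_p^\pm=X_p^\pm$. For $1\le s\le p-1$, the modules $X_s^+$ and $X_{p-s}^-$ are the simple objects of a block $\Cc_s$. Its basic algebra $A_s$ is isomorphic to $\Lambda(\CC^2)\rtimes\mathbb{Z}/2$, with $\mathbb{Z}/2$ acting by parity. This is a symmetric algebra of dimension $8$. Its center and $A_s/[A_s,A_s]$ have dimension $3$, all its Cartan numbers are $2$, and its simple modules have no self-extensions.

Fusion with $X_1^-$ reverses the signs $\pm$, and
\begin{equation}\label{eq:fusion}
X_a^+\boxtimes X_b^+\cong\bigoplus_{t=|a-b|+1}^{\min(a+b-1,\;2p-1-a-b)}X_t^+\ \oplus\bigoplus_{t=2p+1-a-b}^{p}P_t^+,
\end{equation}
where both sums run over $t\equiv a+b+1\pmod2$. Finally, for $1\le s\le p-1$,
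\begin{equation}\label{eq:fusionP}
X_2^+\boxtimes P_s^\pm\cong Q_{s-1}^\pm\oplus Q_{s+1}^\pm,
\end{equation}
where $Q_t^\pm=P_t^\pm$ for $0<t<p$, while $Q_0^\pm=(X_p^\mp)^{\oplus2}$ and $Q_p^\pm=(X_p^\pm)^{\oplus2}$.

\subsection{Sewing}
The dimension of the coinvariants is the same for all smooth pointed curves of a given genus \cite{GZ2}. Suppose that a smooth curve is obtained from another by sewing along two points. Gui and Zhang prove that its conformal blocks are those of the unsewn curve, with the $V^{\otimes2}$-module $\EE=\int_{X\in\Cc}X\otimes X'$ inserted at the two points (\cite{GZ3}, \cite[\S0.3]{GZ5}). The integral sign here denotes an end.

Let $A$ be the basic algebra of $\Cc$. Modules over $V^{\otimes2}$ are the same as $A$-bimodules. Under this identification $X\otimes Y'$ becomes $X\otimes Y^*$, and $\EE$ becomes $A$ \cite[\S0.4]{GZ5}. Let $\Psi$ be the exact functor from bimodules to $\Cc$ with $\Psi(X\otimes Y^*)=X\boxtimes Y'$. Put $H=\Psi(A)$.

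In genus zero, conformal blocks are maps from the fusion product to $V'\cong V$. Both functors are left exact, so this remains true for bimodule insertions, after applying $\Psi$. Removing $g$ handles therefore gives
\begin{equation}\label{eq:rank}
\dim\,[W^1\otimes\cdots\otimes W^n]_C=\dim\Hom\big(W^1\boxtimes\cdots\boxtimes W^n\boxtimes H^{\boxtimes g},\,V\big).
\end{equation}

\begin{lem}\label{lem:handle}
Put $\sigma=X_{p-1}^-$. Up to projective direct summands,
\[
H\cong\bigoplus_{s=1}^{p-1}X_s^+\boxtimes X_s^+\boxtimes(V\oplus\sigma)^{\oplus2}.
\]
In particular, $H$ is a direct sum of simple modules and projective modules.
\end{lem}
\begin{proof}
The two semisimple blocks contribute projective summands to $H$. It remains to compute $H_s=\Psi(A_s)$ for $1\le s\le p-1$.

\medskip\noindent
\textbf{Step (A)} The case $s=1$. The bimodule $A_1$ has the composition factors $S_1\otimes S_2^*$ with $S_1,S_2\in\{V,\sigma\}$, each twice. By \eqref{eq:fusion}, $\sigma\boxtimes\sigma$ is the sum of $V$ and of projective modules outside $\Cc_1$. So $H_1$ is the sum of a projective module and a module $N\in\Cc_1$, in which $V$ and $\sigma$ each have multiplicity $4$.

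For a bimodule $Z$ we have
\[
\Hom(V,\Psi(Z))\cong\{v\in Z: av=va\text{ for all }a\in A\},\qquad\Hom(\Psi(Z),V)\cong(Z/[A,Z])^*.
\]
Indeed, all four functors are left exact. On $Z=X\otimes Y^*$ the first two are naturally $\Hom(Y,X)$, and the last two are naturally $\Hom(X,Y)$. Taking $Z=A_1$ shows that $\Hom(V,N)$ and $\Hom(N,V)$ both have dimension $3$.

Let $b_i$ and $b_i^*$ be dual bases for a symmetrizing form on $A_1$. The element $\sum b_i\otimes b_i^*$ of the bimodule $A_1\otimes A_1$ commutes with $A$. Its image $\sum b_ib_i^*$ in $A_1$ is nonzero, since the form takes the value $8$ on it. So some nonzero map $V\to N$ factors through $\Psi(A_1\otimes A_1)$, which is projective and hence injective. This map therefore extends to the injective hull $P_1^+$ of $V$. The extension is injective on the socle, so $N\cong P_1^+\oplus N_0$.

In $N_0$ the modules $V$ and $\sigma$ each have multiplicity $2$, and $\Hom(V,N_0)$ and $\Hom(N_0,V)$ both have dimension $2$. So there are maps $V^{\oplus2}\hookrightarrow N_0\twoheadrightarrow V^{\oplus2}$. The kernel of the second has no composition factor $V$, so the composite is an isomorphism. As $\sigma$ has no self-extensions, $N_0\cong(V\oplus\sigma)^{\oplus2}$.

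\medskip\noindent
\textbf{Step (B)} The general case. Write the functor $X_s^+\boxtimes-$ on $\Cc_1$ as $F\oplus F^\perp$, where $F$ is the component in $\Cc_s$. By \eqref{eq:fusion}, $F(V)=X_s^+$ and $F(\sigma)=X_{p-s}^-$, while $F^\perp$ takes both simple modules to projective modules. The right adjoint of $F$ is the component in $\Cc_1$ of $X_s^+\boxtimes-$. By \eqref{eq:fusion} again, it takes $X_s^+$ to $V$ and $X_{p-s}^-$ to $\sigma$. So the unit and counit are isomorphisms on simple objects. By exactness they are isomorphisms on all objects, and $F$ is an equivalence $\Cc_1\to\Cc_s$.

Apply $F\oplus F^\perp$ to both sides of the bimodule $A_1$. The summand given by $F$ on both sides is $A_s$. The other three summands are filtered by bimodules $X\otimes Y^*$ with $X$ or $Y$ projective, so $\Psi$ takes them to projective modules. Hence $X_s^+\boxtimes H_1\boxtimes X_s^+$ is the sum of $H_s$ and a projective module. The lemma now follows from Step (A), \eqref{eq:fusion} and the Krull--Schmidt theorem.
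\end{proof}

\subsection{Proof of Theorem \ref{thm:verlinde}}
Let $\Fus$ be the commutative $\CC$-algebra whose basis consists of the $4p-2$ modules that are simple or indecomposable projective, with product $\boxtimes$. It is the complexification of the ring $\Fus^{\rm Simp}$ in \cite[\S6]{DGK}. By Lemma \ref{lem:handle}, $H$ is an element of $\Fus$. Let $\tau$ be the linear functional on $\Fus$ extending $\dim\Hom(-,V)$. It equals $1$ on $X_1^+$ and $P_1^+$, and $0$ on the other basis elements. By \eqref{eq:rank} we must compute $\tau(W^1\cdots W^nH^g)$.

Put $\epsilon=X_1^-$ and $x=X_2^+$. Write $x=z+z^{-1}$, so that symmetric Laurent polynomials in $z$ are polynomials in $x$. Put $[s]=(z^s-z^{-s})/(z-z^{-1})$. The rules \eqref{eq:fusion} and \eqref{eq:fusionP} give
\[
X_s^+=[s]\quad(s\le p),\qquad P_s^+=[p]\,(z^{p-s}+z^{s-p})\quad(s<p).
\]
The case $s=1$ of \eqref{eq:fusionP} gives the relation $[p]\,\gamma=0$, where $\gamma=z^p+z^{-p}-2\epsilon$. Comparing dimensions,
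\[
\Fus=\CC[x,\epsilon]\big/\big(\epsilon^2-1,\ [p]\,\gamma\big).
\]

Every projective module is a multiple of $[p]$. So Lemma \ref{lem:handle} gives
\begin{equation}\label{eq:H1}
H\equiv2\big(1+\epsilon[p-1]\big)\sum_{s=1}^{p-1}[s]^2\pmod{[p]}.
\end{equation}
The element $\gamma=P_{p-1}^+-2X_{p-1}^+-2X_1^-$ vanishes in the Grothendieck ring. That ring has dimension $2p$, so it equals $\Fus/(\gamma)$. The class of $H$ in it is $\sum_{s,\pm}P_s^\pm X_s^\pm$. Now $(z^{p-s}+z^{s-p})[s]=[p]+[2s-p]$, and $\sum_{s=1}^{p-1}[2s-p]=0$. Therefore
\begin{equation}\label{eq:H2}
H\equiv2p\,[p]^2\pmod\gamma.
\end{equation}

The algebra $\Fus$ is the product of its local rings, which are of three kinds.

\medskip\noindent
\emph{Triple points: $x=2\cos\theta_j$ and $\epsilon=(-1)^j$, for $1\le j\le p-1$.} Here $[p]$ has a simple zero and $\gamma$ has a double zero. By \eqref{eq:H2}, $H$ vanishes to order at least two, so $H^2=0$ in the local ring. Since $g\ge2$, these points contribute nothing.

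\medskip\noindent
\emph{The two reduced points $z=\pm1$, $\epsilon=z^p$.} By \eqref{eq:H2}, $H$ takes the value $2p^3$ at both. Evaluation at $z=1$ is the Frobenius--Perron dimension. Multiplication by any element scales the regular element $\rho=\sum_{s,\pm}sP_s^\pm$ by its dimension \cite[\S6.1]{EGNO}, and $\rho$ itself has dimension $2p^3$. So the idempotent of this point is $\rho/2p^3$, and $\tau$ takes the value $1/2p^3$ on it. The automorphism $(z,\epsilon)\mapsto(-z,(-1)^p\epsilon)$ multiplies each basis element by a sign, and it fixes $X_1^+$ and $P_1^+$. So it preserves $\tau$, and the other idempotent gives the same value. At $z=-1$ we have $X_s^+=(-1)^{s-1}s$ and $\epsilon=(-1)^p$. These two points give the first term in the theorem.

\medskip\noindent
\emph{The reduced points $x=2\cos\theta_j$ and $\epsilon=(-1)^{j+1}$, for $1\le j\le p-1$.} Here $[p]=0$ and $\epsilon[p-s]=[s]=\sin s\theta_j/\sin\theta_j$. Since $\sum_{s=1}^{p-1}\sin^2s\theta_j=p/2$, equation \eqref{eq:H1} shows that $H$ takes the value $2p/\sin^2\theta_j$. To find the idempotent, put
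\[
y_s=X_s^++X_{p-s}^--\tfrac14\big(P_s^++P_{p-s}^-\big)\quad(1\le s\le p-1),\qquad y_0=y_p=0.
\]
The fusion rules give $xy_s=y_{s-1}+y_{s+1}$ and $\epsilon y_s=y_{p-s}$. Hence
\[
e_j=\frac{\sin\theta_j}{p}\sum_{s=1}^{p-1}\sin(s\theta_j)\,y_s
\]
satisfies $xe_j=2\cos\theta_j\,e_j$ and $\epsilon e_j=(-1)^{j+1}e_j$. At our point $y_s$ takes the value $2[s]$, so $e_j$ takes the value $1$. Thus $e_j$ is the idempotent. We have $\tau(y_1)=3/4$ and $\tau(y_s)=0$ for $s>1$, so
\[
\tau(e_jH^g)=\frac{3\sin^2\theta_j}{4p}\Big(\frac{2p}{\sin^2\theta_j}\Big)^g=\frac32\Big(\frac{2p}{\sin^2\theta_j}\Big)^{g-1}.
\]
Multiplying by the values of the $W^i$ and summing over $j$ gives the second term. \qed

\begin{remark}
The proof expresses $H^g$ in the basis of $\Fus$, so it determines the module $H^{\boxtimes g}$. By \eqref{eq:rank}, it therefore also applies to modules $W^i$ which are not simple. As a check, for $p=2$ formula \eqref{eq:intro2} equals $2^{2g-1}+(2^{2g}-1)2^{2g-3}$. This is the count expected for even symplectic fermions, with one term for each two-torsion line bundle on $C$.
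\end{remark}

\section{Consequences}\label{sec:cons}

The two theorems together give a statement about $\Bun_{\mathrm{SL}_2}$ in which no vertex algebra appears.

\begin{cor}\label{cor:aut}
For $g\ge2$ and $k\ge0$,
\[
\dim H^0\big(\Bun_{\mathrm{SL}_2},\Aut_{\rm triv}\otimes\Lc^k\big)=2^g(k+2)^{3g-3}+3\cdot2^{2g-3}\dim H^0\big(\Bun_{\mathrm{SL}_2},\Lc^k\big).
\]
\end{cor}
\begin{proof}
Apply Theorems \ref{thm:theta} and \ref{thm:verlinde} with $p=k+2$, and use the classical Verlinde formula.
\end{proof}

For a strongly rational VOA, the Chern characters of the bundles of coinvariants form a cohomological field theory \cite{DGT}. For the triplet this fails already in degree zero, whatever state space is chosen.

\begin{cor}\label{cor:cohft}
There is no cohomological field theory $\Omega$, with a finite dimensional state space containing a vector $v$, such that the degree zero part of $\Omega_{g,n}(v,\dots,v)$ is the rank of the sheaf of coinvariants of $n$ copies of $X_2^+$ for all $g\ge2$ and $n\ge0$.
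\end{cor}
\begin{proof}
The degree zero part of $\Omega$ makes the state space a commutative algebra with an invariant pairing. Let $\eta$ be its handle element. By the gluing axioms, the degree zero part of $\Omega_{g,n}(v,\dots,v)$ is the trace of multiplication by $\eta^{g-1}v^n$. It is therefore an integer combination of the functions $(g,n)\mapsto a^{g-1}b^n$ with $a\ne0$. These functions are linearly independent. In Theorem \ref{thm:verlinde}, the function with $(a,b)=(2p/\sin^2\theta_1,\,2\cos\theta_1)$ has coefficient $3/2$.
\end{proof}

\section{Questions}\label{sec:questions}

Theorem \ref{thm:theta} holds in all simply laced types, but we have computed dimensions only in rank one. Both theorems concern smooth curves.

\begin{question}
What is the dimension of $H^0(\Bun_G,\Aut_{\rm triv}\otimes\Lc^{p-h})$ when $G$ has higher rank?
\end{question}

The two terms of \eqref{eq:intro2} suggest a sum over the nilpotent orbits of $\cG$.

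\begin{question}
Suppose that $g\ge2$ and that $E$ underlies an oper. Do the conformal blocks of $\FT_{p,E}$ have a filtration whose associated graded is the space of sections of $\Lc^p$ on the zero fiber of the Hitchin map?
\end{question}

The eigensheaf of an oper is a quantization of that fiber. A positive answer would explain the term $2^gp^{3g-3}$ as the number of theta functions of level $p$ on a Prym variety.

\begin{question}
Does Theorem \ref{thm:theta} extend to stable curves? For $\Wp$, how would such an extension compare with the coherent sheaves of \cite{DGK}?
\end{question}

\end{document}
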